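\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\epsilon}
\newcommand{\no}{\noindent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Solutions of the Schlesinger equations without movable poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A solution of the Schlesinger equations is meromorphic on the universal cover of the configuration space, with poles at the zeros of its tau-function. We determine when there are no poles at all, for $2\times2$ systems with any number of singular points, that is, for the Garnier systems in any number of variables. Suppose that the exponents $\theta_i$ are not integers, that the monodromy group is Zariski dense, and that the braid group orbit is infinite. Then the solution is free of poles if and only if the $\theta_i$ are real, $|\theta_i|<1$, $\sum|\theta_i|\le2$, and the monodromy is unitary or of Deroin--Tholozan type. If the monodromy is of neither type, the poles are dense in the configuration space.
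\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The Schlesinger equations
\begin{equation}\label{sch}
\frac{\partial A_i}{\partial t_k}=\frac{[A_k,A_i]}{t_k-t_i}\quad(i\ne k),
\qquad A_1+\dots+A_n=0
\end{equation}
express the condition that the monodromy of the Fuchsian system
\begin{equation}\label{ode}
\Psi_z=\sum_{i=1}^n\frac{A_i}{z-t_i}\,\Psi
\end{equation}
does not change when the singular points $t_i$ move. We shall take the $A_i$ to be $2\times2$ matrices with eigenvalues $\pm\theta_i/2$, where the ``exponents'' $\theta_i$ are complex numbers which are not integers. Then (\ref{sch}) reduces to the sixth Painlev\'e equation when $n=4$, and to the Garnier system in $n-3$ variables when $n\ge5$.

Let $Z_n$ be the space of $n$-tuples of distinct points of $\C$. By theorems of Malgrange \cite{Mal} and Miwa \cite{Mi}, every solution of (\ref{sch}) continues meromorphically to the universal cover $\tilde Z_n$. Its poles form the Malgrange divisor $\Theta$, which is the zero set of the tau-function. These theorems do not say whether $\Theta$ is empty. When it is, we call the solution {\em global.}

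The question of which solutions are global has been answered in special cases. Triangular solutions are global, as (\ref{sch}) then reduces to linear equations (see \cite{GL}). For the sixth Painlev\'e equation there are two closely related results. Chen, Kuo and Lin \cite{CKL} showed that, for the parameters $(\frac98,-\frac18,\frac18,\frac38)$, exactly four solutions have no poles in $\C-\{0,1\}$. Eremenko, Gabrielov and Hinkkanen \cite{EGH} found, for all parameters, the solutions which omit the four values $0,1,t,\infty$ simultaneously. Both arguments use the elliptic form of that equation. We know of no previous classification for the Garnier systems.

In this article we answer the question for all $n$ and all non-integer exponents. We exclude only those solutions whose monodromy group is not Zariski dense in $\mathrm{SL}_2\C$, or whose braid group orbit is finite. The remaining solutions will be called {\em non-degenerate.} Let us describe the results.

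\no{\em Monodromy criterion for global solutions: }
Consider the following conditions.

(*) The $\theta_i$ are real, $|\theta_i|<1$ for all $i$, and $|\theta_1|+\dots+|\theta_n|\le2$.

(**) The monodromy of (\ref{ode}) along each simple closed curve has eigenvalues of modulus one.

\no We prove that a non-degenerate solution is global if and only if (*) and (**) hold (Theorem \ref{main}). Condition (**) then means that the monodromy is either unitary or one of the representations into $\mathrm{SU}(1,1)$ found by Deroin and Tholozan \cite{DT}.

Sufficiency comes from a positivity argument for the Riemann--Hilbert problem. Necessity is harder, and needs two further ingredients. One is an a priori estimate for solutions which are holomorphic on a ball. The other is a sum rule, obtained by averaging the Hamiltonian over a compact family of global solutions.

\no{\em Distribution of poles: }
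If (**) fails for a non-degenerate solution, then each open subset of $Z_n$ contains a pole of some branch (Corollary \ref{cor}). This is always so if one of the exponents is not real.

We shall use the work of Cantat--Loray \cite{CL}, Maret \cite{Mar}, Golsefidy--Tamam \cite{GT} and Bouilly--Faraco--Maret \cite{BFM} on braid group orbits. Section \ref{data} describes the monodromy data and states the results that we quote. In section \ref{vanishing} we prove solvability of the Riemann--Hilbert problem under (*). In section \ref{collision} we let two singular points collide, and deduce the sum rule. The classification is carried out in section \ref{global}. The a priori estimate, which is independent of the rest, is proved in the Appendix.

\section{The monodromy data}\label{data}

\subsection{The Riemann--Hilbert problem} $ $

By a {\em tuple} with exponents $\theta\in(\C-\Z)^n$ we mean $M=(M_1,\dots,M_n)$, where
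\[
M_i\in\mathrm{SL}_2\C,\qquad M_1\cdots M_n=I,\qquad \tr M_i=2\cos\pi\theta_i .
\]
Conjugate tuples will be identified. Put $\Lambda_i=\diag(\theta_i/2,-\theta_i/2)$ and write $M_i=C_i^{-1}e^{2\pi\ii\Lambda_i}C_i$. The signs of the $\theta_i$ play no role. A point $t\in\tilde Z_n$ specifies $t_1,\dots,t_n$ together with a system of loops around them.

\no{\bf Riemann--Hilbert problem:} {\em Find a multivalued holomorphic invertible matrix $\Psi$ on $\PP^1-\{t_1,\dots,t_n\}$, with monodromy $\Psi\mapsto\Psi M_i$ around $t_i$, such that $\Psi C_i^{-1}(z-t_i)^{-\Lambda_i}$ is holomorphic and invertible at $t_i$.}

A solution satisfies a system (\ref{ode}). Conversely, a system (\ref{ode}) with exponents $\theta$ and monodromy $M$ provides a solution. The row vectors which satisfy the same conditions, apart from invertibility, are the sections of a vector bundle $E_t$ on $\PP^1$ with trivial determinant. Thus $E_t\cong\OO(k)\oplus\OO(-k)$ with $k\ge0$, and the problem is solvable exactly when $k=0$. If $k>0$ there is a nonzero section which vanishes at $z=\infty$.

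Let $\Theta(M,\theta)\subset\tilde Z_n$ be the set where $k>0$. On its complement, the normalization $\Psi(\infty)=I$ gives a holomorphic solution of (\ref{sch}). Unless it is all of $\tilde Z_n$, the set $\Theta(M,\theta)$ is the polar set of this solution and the zero set of its tau-function (\cite{Mal},\cite{Mi}). We say that $M$ is {\em global for $\theta$} if $\Theta(M,\theta)$ is empty.

If $M$ is irreducible, then $\Theta(M,\theta)$ is nowhere dense (\cite{Bo},\cite{He}). If in addition $n=3$, it is empty. Indeed, for $k>0$ the connection would induce a map $\OO(k)\to\OO(-k)\otimes\OO(1)$. This map must vanish, so $\OO(k)$ would be invariant.

Off $\Theta$, the functions
\[
g_{ij}=\tr A_iA_j
\]
depend holomorphically on $M$ and $t$. They are unchanged when a M\"obius transformation is applied to $t_1,\dots,t_n$. They satisfy $g_{ii}=\theta_i^2/2$ and $\sum_jg_{ij}=0$.

\subsection{The braid group} $ $

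A change of the system of loops acts on $M$ through the {\em moves}
\[
(M_i,M_{i+1})\mapsto(M_iM_{i+1}M_i^{-1},M_i)
\]
and their inverses. The moves permute the exponents, and they preserve the property of being global. Pure braids correspond to the deck transformations of $\tilde Z_n$.

Any entry can be moved, unchanged, to any position; the entries that it passes are conjugated by it. Up to conjugation, the moves include the cyclic permutations. The traces of the monodromy along simple closed curves will be called the {\em simple traces} of $M$. They are the numbers $\tr N_1\cdots N_m$, where $N$ runs through the orbit of $M$. The simple traces include all $\tr M_{i_1}\cdots M_{i_m}$ with $i_1<\dots<i_m$, and the trace of any word is a polynomial in these with rational coefficients.

An orbit is {\em bounded} if the trace of each fixed word is bounded on it. A tuple is {\em non-degenerate} if it generates a Zariski dense subgroup of $\mathrm{SL}_2\C$ and its orbit is infinite.

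\subsection{Unitary and Deroin--Tholozan tuples} $ $

When $\theta$ is real we define the {\em reduced exponents} $\beta_i\in(0,1)$ by $\cos\pi\beta_i=\cos\pi\theta_i$. We have $|\theta_i|\ge\beta_i$, with equality if and only if $|\theta_i|<1$. A tuple is {\em unitary} if it can be conjugated into $\mathrm{SU}(2)$.

\begin{definition}
Let $\alpha_1,\dots,\alpha_n>0$ with $\sum\alpha_i<1$. Let $\tilde R_i$ be rotations of the hyperbolic disc through $2\pi\alpha_i$, regarded as elements of the universal cover of $\mathrm{SU}(1,1)$. Assume that $\tilde R_1\cdots\tilde R_n$ is the rotation through $2\pi$. Their images $R_i\in\mathrm{SU}(1,1)$ then have product $-I$. Let $J\subset\{1,\dots,n\}$ have odd cardinality, and put $M_i=-R_i$ for $i\in J$ and $M_i=R_i$ otherwise. We call $M$ a {\em DT tuple} of type $(\alpha,J)$.
\end{definition}

Up to orientation these are the supra-maximal representations of \cite{DT}. Here $\beta_i=1-\alpha_i$ for $i\in J$ and $\beta_i=\alpha_i$ otherwise. Hence
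\begin{equation}\label{J}
\textstyle\sum\beta_i\le2\iff|J|=1 .
\end{equation}

By a {\em family} $K$ we mean a nonempty set of one of two kinds: all irreducible unitary tuples with given $\beta$, or all DT tuples of a given type. It is a manifold of real dimension $2n-6$. We shall use the following known results.

\no(R1) (\cite{Bi}.) An irreducible unitary tuple with reduced exponents $\beta$ exists if and only if $\sum|\beta_i-v_i|>1$ for every $v\in\{0,1\}^n$ with $\sum v_i$ odd.

\no(R2) (\cite{DT}.) DT tuples of every type exist. They are irreducible, and they satisfy (**). For each $t$ there is an equivariant holomorphic map $w$ from the universal cover of $\PP^1-\{t_1,\dots,t_n\}$ to the disc. The integral over the punctured sphere of the hyperbolic area form, pulled back by $w$, is the volume of the representation, namely $2\pi(1-\sum\alpha_i)$.

\no(R3) (\cite{Mar}.) Let $M$ be an irreducible tuple in $\mathrm{SL}_2\R$ whose monodromy along every simple closed curve is elliptic or $\pm I$. Then $M$ is a DT tuple.

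\no(R4) (\cite[Theorem J]{GT} in the unitary case, \cite{BFM} in the DT case.) If a non-degenerate tuple belongs to a family $K$, then its pure braid orbit is dense in $K$.

\no(R5) (\cite[Theorems B and C]{CL}; see also \cite{BG}.) If four matrices in $\mathrm{SL}_2\C$ with product $I$ have a bounded infinite orbit in the character variety, then their traces lie in $[-2,2]$.

\section{Solvability of the Riemann--Hilbert problem for all $t$}\label{vanishing}

The unitary case of the next proposition is a vanishing lemma in the sense of \cite{FIKN}. It is a form of the easy half of the Mehta--Seshadri theorem \cite{MS}.

\begin{proposition}\label{suff}
If $\theta$ satisfies {\em(*)}, then every tuple which has exponents $\theta$ and belongs to a family is global for $\theta$.
\end{proposition}

\begin{proof}
We may assume that $\theta=\beta$. Let $M$ be unitary, and suppose that $f$ is a nonzero section of $E_t$ with $f(\infty)=0$. The function
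\[
\log\|f\|+\tfrac12\sum\theta_i\log|z-t_i|
\]
is single-valued and subharmonic. It is bounded above near each $t_i$. It is also bounded above near $\infty$, because $\sum\theta_i\le2$. Therefore it is constant, and $\log\|f\|$ is harmonic. This forces the ratio $f_1/f_2$ to be constant, so $M$ is reducible, a contradiction.

Next, let $M$ be a DT tuple, and let $w$ be as in (R2). The vector $(w,1)$ spans a line subbundle $L$ of $E_t$ away from the $t_i$. On $L$ the invariant form $\|f\|^2=|f_2|^2-|f_1|^2$ is positive.

Near $t_i$ put $x=z-t_i$, and conjugate within $\mathrm{SU}(1,1)$ so that $M_i=\pm\diag(e^{\pi\ii\alpha_i},e^{-\pi\ii\alpha_i})$. As $w$ is bounded and equivariant, $w=x^{\alpha_i}u$ with $u$ holomorphic at $x=0$. The sections of $E_t$ are the vectors $(x^{e_i}h_1,x^{-e_i}h_2)$ with $h_1,h_2$ holomorphic, where
\[
2e_i=\alpha_i-1\ \text{ if }i\in J,\qquad 2e_i=\alpha_i\ \text{ if }i\notin J .
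\]
Thus $x^{-e_i}(w,1)$ is a non-vanishing local section. It generates the extension of $L$ across $t_i$, and its norm is comparable to $|x|^{-e_i}$.

Let $s$ be a meromorphic section of $L$. We have $\log\|s\|=\log|s_2|+\frac12\log(1-|w|^2)$, and $-\Delta\log(1-|w|^2)$ is the area density of $w$. The distribution $\frac1{2\pi}\Delta\log\|s\|$ has total mass zero, so
\[
\deg L=\sum e_i+\tfrac12\Big(1-\sum\alpha_i\Big)=\tfrac12(1-|J|).
\]
This is zero by (\ref{J}). Hence $E_t$ is an extension of $\OO$ by $\OO$, which is trivial.
\end{proof}

\section{Collision of two singular points}\label{collision}

\subsection{The limit of the Riemann--Hilbert problem} $ $

Assume that $M_1,M_2$ generate an irreducible group, and that $\tr M_1M_2=2\cos\pi\sigma$ with $0<\sigma<1$. Put
\[
M'=(M_1M_2,M_3,\dots,M_n),\qquad\theta'=(\sigma,\theta_3,\dots,\theta_n).
\]
Given $t'=(t_2,\dots,t_n)\in\tilde Z_{n-1}$, we take $t_1=t_2+\eps$, where $\eps\to0$ with bounded argument. The loops are chosen so that a small circle around $t_1,t_2$ has monodromy $M_1M_2$. Part (a) of the following lemma is a weak form of the asymptotics of Jimbo \cite{Ji}.

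\begin{lemma}\label{collide}
{\em(a)} If $t'\notin\Theta(M',\theta')$, then $t\notin\Theta(M,\theta)$ for small $\eps$, and
\[
g_{12}\to\tfrac14(\sigma^2-\theta_1^2-\theta_2^2),\qquad g_{1j}=O(|\eps|^{-\sigma})\quad(j\ge3).
\]
This holds uniformly on compact sets of tuples which satisfy the hypotheses.

{\em(b)} If $M'$ is irreducible and $M$ is global for $\theta$, then $M'$ is global for $\theta'$.
\end{lemma}

\begin{proof}
Put $\Lambda=\diag(\sigma/2,-\sigma/2)$ and $x=z-t_2$. The problem with three singular points is solvable. So there is a solution $\Phi(\zeta)$ of a system
\[
\Phi_\zeta=\Big(\frac{B_1}{\zeta-1}+\frac{B_2}{\zeta}\Big)\Phi,\qquad B_1+B_2=\Lambda,
\]
with exponents $\theta_1,\theta_2$ and monodromy $M_1,M_2$. For $|\zeta|>1$ we may write $\Phi=G(\zeta)\zeta^\Lambda C$, where $G=I+O(1/\zeta)$. Then
\[
\Phi_\eps:=\eps^\Lambda\Phi(x/\eps)=G_\eps\,x^\Lambda C,\qquad G_\eps=\eps^\Lambda G(x/\eps)\eps^{-\Lambda},
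\]
and $G_\eps=I+O(|\eps|^{1-\sigma})$ on a fixed small circle $|x|=r$.

Let $E'_{t'}$ be the bundle of $(M',\theta')$. Outside the circle it coincides with $E_t$. Inside the circle, the rows of $x^\Lambda C$ form a frame of $E'_{t'}$, and the rows of $\Phi_\eps$ form a frame of $E_t$.

(a) Let $\Psi'=H(x)x^\Lambda C$ solve the problem for $M'$. We look for $\Psi$ in the form $R\Psi'$ outside the circle and $RH\Phi_\eps$ inside. The jump of $R$ is $HG_\eps H^{-1}=I+O(|\eps|^{1-\sigma})$. Hence $R$ exists for small $\eps$, and tends uniformly to $I$. The residues $A_j$ with $j\ge3$ remain bounded. Writing $F=RH$ inside the circle, we have
\[
A_i=F(t_i)\,\eps^\Lambda B_i\,\eps^{-\Lambda}F(t_i)^{-1}\qquad(i=1,2).
\]
This gives the estimate for $g_{1j}$. It also gives $g_{12}=\tr(B_1QB_2Q^{-1})$, where
\[
Q=\eps^{-\Lambda}F(t_1)^{-1}F(t_2)\eps^\Lambda=I+O(|\eps|^{1-\sigma}).
\]
Finally, $\tr B_1B_2=\frac14(\sigma^2-\theta_1^2-\theta_2^2)$.

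(b) Suppose that $t'_0\in\Theta(M',\theta')$. For $t'$ in a polydisc around $t'_0$, choose a frame of $E'_{t'}$ on $\{|x|>r/2\}\cup\{\infty\}$ which depends holomorphically on $t'$. Such a frame exists because holomorphic bundles on polydiscs are trivial. Then $E'_{t'}$ is described by a transition matrix $V(t')$ on the circle, and $E_t$ is described by $G_\eps V(t')$.

A bundle of degree zero is trivial exactly when the Toeplitz operator of its transition matrix is invertible. These operators are Fredholm of index zero. Near a given one, the non-invertible operators form the zero set of a holomorphic function $\delta$, the determinant of a finite-dimensional Schur complement.

Now $\delta(V(t'))$ vanishes at $t'_0$. It does not vanish identically, since $M'$ is irreducible. It is the uniform limit of the holomorphic functions $\delta(G_\eps V(t'))$. By Hurwitz's theorem these have zeros for small $\eps$, so $M$ is not global.
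\end{proof}

\subsection{The sum rule} $ $

Let $n=4$, and let $K$ be a family. It lies in the bounded part of the real Fricke cubic, and it carries Goldman's area form. This form is invariant under pure braids and has finite total area. We normalize it to a probability measure $\nu$.

For $j=2,3,4$, choose a simple closed curve which separates $t_1,t_j$ from the other two points. Write its trace as $2\cos\pi\sigma_j$ with $0\le\sigma_j\le1$. As $\nu$ is invariant, the number
\[
m_j=\int_K\sigma_j^2\,d\nu
\]
does not depend on the choice of curve.

\begin{proposition}\label{sumrule}
If all tuples in $K$ are global for $\theta$, then
\[
m_2+m_3+m_4=\theta_1^2+\theta_2^2+\theta_3^2+\theta_4^2 .
\]
\end{proposition}

\begin{proof}
Fix $t_2,t_3,t_4$ and let $t_1$ vary in $\PP^1-\{t_2,t_3,t_4\}$. The value $t_1=\infty$ is allowed, by M\"obius invariance. By Theorem \ref{apriori} the $g_{1j}$ are bounded on $K$, locally uniformly in $t_1$. Hence
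\[
\omega=\sum_{j=2}^4\Big(\int_Kg_{1j}\,d\nu\Big)\frac{dt_1}{t_1-t_j}
\]
is holomorphic for $t_1\ne t_2,t_3,t_4,\infty$. It is single-valued, because continuation along a loop acts on $K$ by a pure braid. Since $g_{12}+g_{13}+g_{14}=-\theta_1^2/2$, its residue at $\infty$ is $\theta_1^2/2$.

To find the residue at $t_2$, call a value of $\sigma_2$ exceptional if it is $0$ or $1$, or if $\cos\pi\sigma_2$ is one of $\cos\pi(\theta_1\pm\theta_2)$, $\cos\pi(\theta_3\pm\theta_4)$. The exceptional values occur on a set of measure zero. At all other values both $(M_1,M_2)$ and $(M_3,M_4)$ are irreducible.

Let $K^\circ\subset K$ be the set where $\sigma_2$ lies in a given compact set of non-exceptional values. It is compact. It is preserved when $t_1$ goes round $t_2$, as this does not change $M_1M_2$. So the form $\omega^\circ$, defined like $\omega$ but with $K^\circ$ in place of $K$, is single-valued on a punctured disc around $t_2$. By Lemma \ref{collide} (a) it has at most a simple pole there, and on any fixed small circle
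\[
\frac1{2\pi\ii}\oint\omega^\circ=\tfrac14\int_{K^\circ}(\sigma_2^2-\theta_1^2-\theta_2^2)\,d\nu .
\]
Let $K^\circ$ exhaust $K$ up to measure zero. By bounded convergence on the circle, $\omega$ has residue $\frac14(m_2-\theta_1^2-\theta_2^2)$ at $t_2$. The residues at $t_3,t_4$ are given by the analogous formulae. The four residues add up to zero, and this is the stated identity.
\end{proof}

\section{Classification of the global solutions}\label{global}

\subsection{The monodromy} $ $

A global solution with irreducible monodromy has a bounded orbit (Corollary \ref{compact}). In positive genus, bounded orbits were classified in \cite{BGMW} by studying Dehn twists. We use the same tool.

\begin{proposition}\label{bounded}
Let $M$ be a non-degenerate tuple with bounded orbit. Then $\theta$ is real, and $M$ belongs to a family.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the set of tuples whose characters lie in the closure of the orbit of $M$. It is preserved by moves. A {\em splitting} is a choice of $N\in\mathcal B$ and of $m$ with $1\le m<n$. Its {\em blocks} are $(N_1,\dots,N_m)$ and $(N_{m+1},\dots,N_n)$, and we put $P=N_1\cdots N_m$. Moves within a block do not change $P$.

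\no{\em Step 1: the possible traces.}
If one block is reducible, then $\tr P$ lies in the finite set
\[
T=\Big\{2\cos\pi\sum\eps_i\theta_i\ \Big|\ \eps_i\in\{0,\pm1\}\Big\}.
\]
Suppose that both blocks are irreducible. The full twist conjugates one block by $P$. Hence $\tr(XP^kYP^{-k})$ is bounded in $k\in\Z$, for all words $X$ in the first block and $Y$ in the second. By Burnside's theorem the words in either block span all $2\times2$ matrices. So $\mathrm{Ad}\,P^k$ is bounded, and $P$ is elliptic or $\pm I$.

Call a splitting {\em good} if $\tr P\notin T$ and $\tr P\notin2\cos\pi\Q$. Then both blocks are irreducible, $2\le m\le n-2$, and $P$ is elliptic of infinite order. The orbit of $M$ contains a good splitting. Indeed, as the orbit is infinite, $M$ has infinitely many simple traces. They lie in a finitely generated field, and such a field contains only finitely many elements of $2\cos\pi\Q$.

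\no{\em Step 2: in a good splitting, an entry which does not commute with $P$ is elliptic.}
Take $P$ diagonal. By a cyclic permutation we may assume that the entry is in the first block, and we move it to position $m$. Suppose, say, that its $(1,2)$ component is nonzero. As the second block is irreducible, one of its entries has a nonzero $(2,1)$ component. We move that entry to position $m+1$.

Then $\tr(N_mP^kN_{m+1}P^{-k})$ takes infinitely many values as $k$ varies. Thus the quadruple
\[
(N_1\cdots N_{m-1},\ N_m,\ N_{m+1},\ N_{m+2}\cdots N_n)
\]
has an infinite orbit. This orbit is bounded, because braids of the four groups are braids of the $n$ points. By (R5), $\tr N_m\in[-2,2]$. As the exponents are not integers, $N_m$ is elliptic.

\no{\em Step 3: in a good splitting, if $N_i$ is not elliptic, then its block preserves the pair of eigenlines of $N_i$.}
Let $N_k$ be another entry of this block. Moves within the block produce an entry $N_k^{\pm1}N_iN_k^{\mp1}$. By Step 2, both this entry and $N_i$ commute with $P$. They therefore have the same pair of eigenlines, and $N_k$ preserves this pair.

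\no{\em Step 4: $\theta$ is real.}
Take a good splitting in the orbit of $M$, with $P$ diagonal. Suppose that some entry, which we may place in the first block, is not elliptic. By Steps 2 and 3 it is diagonal, and each entry of this block is diagonal or anti-diagonal. The block is irreducible, so it has an anti-diagonal entry. Move this to position $m$. Then $R=N_1\cdots N_{m-1}$ is anti-diagonal, and one of $N_1,\dots,N_{m-1}$ is diagonal and not elliptic.

By Zariski density, some entry $Q$ of the second block is neither diagonal nor anti-diagonal. Move it to position $m+1$. The powers of $P$ are dense in the circle of matrices $D_s=\diag(e^{\ii s},e^{-\ii s})$. Hence we remain in $\mathcal B$ if we conjugate the second block by any $D_s$. After one further move, we obtain a splitting with first block
\[
(N_1,\dots,N_{m-1},\,D_sQD_s^{-1}).
\]
Its product has trace $R_{12}Q_{21}e^{-2\ii s}+R_{21}Q_{12}e^{2\ii s}$, which is not constant in $s$. So this splitting is good for some $s$. This contradicts Step 3, since $D_sQD_s^{-1}$ is neither diagonal nor anti-diagonal. Thus all entries are elliptic.

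\no{\em Step 5: conclusion.}
Now $T\subset[-2,2]$, so all simple traces are real by Step 1. The character of $M$ is therefore real, and $M$ can be conjugated into $\mathrm{SU}(2)$ or $\mathrm{SL}_2\R$ (\cite[Proposition III.1.1]{MoSh}). Consider the second case. A reducible block of real elliptic matrices preserves a non-real line and its complex conjugate, so its product is elliptic or $\pm I$. Together with Step 1, this shows that (R3) applies.
\end{proof}

\subsection{The exponents} $ $

\begin{proposition}\label{exponents}
Let $n\ge4$. If all tuples in a family $K$ are global for $\theta$, then $\theta$ satisfies {\em(*)}.
\end{proposition}

\begin{proof}
Let $n=4$. Changing the signs of all four matrices takes $K$ to a family with reduced exponents $1-\beta_i$. It preserves $\nu$ and the $\sigma_j$. One of the vectors $(\beta_i)$, $(1-\beta_i)$ has sum at most $2$; call it $\beta^\ast$. By Proposition \ref{suff}, the corresponding family is global for $\beta^\ast$. Applying Proposition \ref{sumrule} to both $\theta$ and $\beta^\ast$, we obtain
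\[
\sum(\beta^\ast_i)^2=m_2+m_3+m_4=\sum\theta_i^2\ge\sum\beta_i^2 .
\]
If $\sum\beta_i>2$, the left hand side equals $\sum\beta_i^2+4-2\sum\beta_i$, which is too small. So $\sum\beta_i\le2$, and we may take $\beta^\ast=\beta$. Equality then holds above, which gives $|\theta_i|=\beta_i$ for all $i$.

For $n\ge5$ we use induction. Suppose that $K'$ is a family with reduced exponents $(\sigma,\beta_3,\dots,\beta_n)$. Suppose also that each of its elements is $M'$ for some $M\in K$ with $(M_1,M_2)$ irreducible. By Lemma \ref{collide} (b), all tuples of $K'$ are global for $(\sigma,\theta_3,\dots,\theta_n)$. Hence
\begin{equation}\label{ind}
|\theta_i|<1\quad(i\ge3),\qquad\sigma+S\le2,\quad\text{where }S=\beta_3+\dots+\beta_n .
\end{equation}
We shall construct such $K'$ for any ordering of the indices. This gives $|\theta_i|<1$ for all $i$, and it remains only to prove that $\sum\beta_i\le2$.

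\no{\em The unitary case.}
Let $d_0,d_1$ be the $\ell^1$-distances from $(\beta_3,\dots,\beta_n)$ to the even and to the odd vertices of the unit cube. Define $c_0,c_1$ in the same way for $(\beta_1,\beta_2)$. Thus
\[
c_0=\min(\beta_1+\beta_2,\,2-\beta_1-\beta_2)\le1,\qquad c_1=1-|\beta_1-\beta_2|\le1 .
\]
By (R1), irreducible unitary tuples exist for both $(\beta_1,\beta_2,\sigma)$ and $(\sigma,\beta_3,\dots,\beta_n)$ when
\[
\max(1-c_1,\,1-d_1)<\sigma<\min(c_0,\,d_0).
\]
This interval is not empty. We have $c_0+d_1>1$ and $c_1+d_0>1$ by (R1) for $K$. We have $c_0+c_1>1$ and $d_0+d_1>1$ because neither point lies on an edge of its cube. For $\sigma$ in the interval, the triple can be conjugated in $\mathrm{SU}(2)$ so as to attach to any tuple of the second kind. This provides $K'$, and (\ref{ind}) gives
\[
\min(c_0,d_0)+S\le2 .
\]

Now order the indices so that $\beta_1,\beta_2$ are the two smallest. As $S$ has at least three terms, $S>\beta_1+\beta_2$. So the minimum cannot equal $2-\beta_1-\beta_2$. Nor can it be the distance to an even vertex $v\ne0$, since
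\[
\sum_{i\ge3}|\beta_i-v_i|+S=\sum_{i\ge3}v_i+2\sum_{i\ge3,\ v_i=0}\beta_i>2 .
\]
The minimum is therefore $\beta_1+\beta_2$ or $S$, and in either case $\sum\beta_i\le2$.

\no{\em The DT case.}
Let $K$ have type $(\alpha,J)$, and choose $\alpha'$ with
\[
\alpha_1+\alpha_2<\alpha'<1-\alpha_3-\dots-\alpha_n .
\]
There is a hyperbolic triangle with angles $\pi\alpha_1,\pi\alpha_2,\pi(1-\alpha')$. It expresses any rotation through $2\pi\alpha'$ as a product $\tilde R_1\tilde R_2$ of rotations through $2\pi\alpha_1,2\pi\alpha_2$ with distinct centres. Hence we may take for $K'$ the family of type $((\alpha',\alpha_3,\dots,\alpha_n),J')$. Here $J'$ agrees with $J$ on $\{3,\dots,n\}$, and it contains the merged index when exactly one of $1,2$ lies in $J$. By (\ref{ind}) and (\ref{J}), $|J'|=1$.

If some index is not in $J$, we take it as the index $1$, and then $|J|=|J'|=1$. Otherwise $|J'|=n-2\ge3$, which is impossible. So $\sum\beta_i\le2$ by (\ref{J}).
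\end{proof}

\subsection{The main result} $ $

\begin{theorem}\label{main}
Let $n\ge4$ and $\theta\in(\C-\Z)^n$. For a non-degenerate solution of (\ref{sch}) with exponents $\theta$, the following are equivalent:

{\em(i)} the solution is holomorphic on $\tilde Z_n$;

{\em(ii)} its tau-function has no zeros;

{\em(iii)} condition {\em(*)} holds, and the monodromy is unitary or a DT tuple;

{\em(iv)} conditions {\em(*)} and {\em(**)} hold.
\end{theorem}

\begin{proof}
Both (i) and (ii) say that $\Theta(M,\theta)$ is empty. Proposition \ref{suff} shows that (iii) implies (i).

Assume (i). By Corollary \ref{compact} (a) the orbit of $M$ is bounded. By Proposition \ref{bounded}, $M$ belongs to a family $K$. Its orbit consists of global tuples, and is dense in $K$ by (R4). By Corollary \ref{compact} (b) all tuples of $K$ are global. Now Proposition \ref{exponents} gives (*), so (iii) holds.

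Finally, (iii) implies (iv) by (R2). Conversely, (**) bounds the simple traces, and hence the orbit. So (iv) implies (iii) by Proposition \ref{bounded}.
\end{proof}

\begin{corollary}\label{cor}
{\em(a)} Suppose that {\em(*)} holds and that $2\max|\theta_i|\ne\sum|\theta_i|$. Then there is exactly one family with these exponents. It is unitary if $2\max|\theta_i|<\sum|\theta_i|$, and of DT type otherwise. All its members are global, and they include every non-degenerate global solution. For any other $\theta$, every non-degenerate solution has poles.

{\em(b)} If a non-degenerate solution does not satisfy {\em(**)}, then the image of $\Theta$ is dense in $Z_n$.
\end{corollary}

\begin{proof}
(a) Assume (*). In (R1), the inequalities with $\sum v_i\ge3$ hold automatically, and the others say that $2\max\beta_i<\sum\beta_i$. A DT tuple must have $J=\{j\}$, and then the condition $\sum\alpha_i<1$ says that $2\beta_j>\sum\beta_i$. Now apply Proposition \ref{suff} and Theorem \ref{main}.

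(b) If the image misses a ball, then the orbit is bounded, by Corollary \ref{compact} (a). Proposition \ref{bounded} and (R2) then give (**).
\end{proof}

\begin{remark}
(1) The closure of the region (*) is the convex hull of the roots $\pm e_i\pm e_j$ of $D_n$. Although unitary monodromy is compatible with many other real exponents, a non-degenerate unitary solution has poles whenever its exponents leave this region.

\no(2) Some non-degeneracy hypothesis is necessary, as the triangular solutions show. For $n\ge7$, Zariski density already implies that the orbit is infinite (\cite{LLL},\cite{BM}).

\no(3) We have not classified the global solutions which are degenerate or which have an integer exponent. Nor have we considered systems of higher rank.
\end{remark}

\section{Appendix: An a priori estimate}

\begin{theorem}\label{apriori}
Fix $\theta$, and let $B$ be an open ball in $Z_n$ with centre $t^0$. There is a constant $C$ such that $|g_{ij}(t^0)|\le C$ for every solution of (\ref{sch}) which has exponents $\theta$ and is holomorphic on $B$.
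\end{theorem}

Applied to smaller balls, the theorem gives bounds which are locally uniform in $t$.

\begin{proof}
We use rescaling, as in Zalcman's lemma \cite{Za}. Put $h_{ijk}=\tr(A_i[A_j,A_k])$, which is antisymmetric in its indices. Traceless $2\times2$ matrices satisfy
\[
h_{ijk}^2=-2\det(g_{ab})_{a,b\in\{i,j,k\}},\qquad
\tr([A_i,A_j][A_k,A_l])=2(g_{il}g_{jk}-g_{ik}g_{jl}).
\]
Let $i,j,k,l$ denote distinct indices, and write $c_a=1/(t_l-t_a)$. From (\ref{sch}) we obtain
\begin{align}
\partial g_{ij}/\partial t_l&=(c_i-c_j)\,h_{ijl},\label{dg}\\
\partial h_{ijk}/\partial t_l&=2\big((c_i-c_j)p_1+(c_j-c_k)p_2+(c_k-c_i)p_3\big),\label{dh}
\end{align}
where $p_1=g_{ij}g_{kl}$, $p_2=g_{jk}g_{il}$, $p_3=g_{ki}g_{jl}$.

Put $\mu=\max_{a,b}|g_{ab}|^{1/2}$. Suppose that $\mu(t^0)\to\infty$ along a sequence of solutions. Let $r$ be half the radius of $B$. For each solution, let $t^\ast$ maximize $(r-|t-t^0|)\mu(t)$ on the ball $|t-t^0|\le r$. Put $\lambda=\mu(t^\ast)$ and $\varrho=\frac12(r-|t^\ast-t^0|)\lambda$. Then $\lambda$ and $\varrho$ tend to infinity, and $\mu\le2\lambda$ on the ball $|t-t^\ast|\le\varrho/\lambda$.

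The functions
\[
\lambda^{-2}g_{ab}(t^\ast+s/\lambda),\qquad\lambda^{-3}h_{abc}(t^\ast+s/\lambda)
\]
are therefore uniformly bounded for $|s|\le\varrho$. Along a subsequence, $t^\ast$ converges in $B$, and these functions converge to bounded entire functions. The limits are constants, which we denote again by $g_{ab}$ and $h_{abc}$. They satisfy
\[
g_{aa}=0,\qquad\sum_bg_{ab}=0,\qquad\max|g_{ab}|=1 .
\]
They also make the right hand sides of (\ref{dg}) and (\ref{dh}) vanish, where the $c_a$ are now evaluated at the limit of $t^\ast$. Note that the $c_a$ are distinct.

By (\ref{dg}), all $h_{ijk}$ vanish. Hence $g_{ij}g_{jk}g_{ki}=0$, and in particular $p_1p_2p_3=0$. Any four traceless matrices are linearly dependent, so their Gram determinant vanishes. In the limit this reads
\[
p_1^2+p_2^2+p_3^2-2p_1p_2-2p_2p_3-2p_3p_1=0 .
\]
If, say, $p_3=0$, then $p_1=p_2$, and (\ref{dh}) gives $(c_i-c_k)p_1=0$. Thus $p_1=p_2=p_3=0$.

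Consider the graph on $\{1,\dots,n\}$ in which $a,b$ are joined when $g_{ab}\ne0$. It has at least one edge. We have shown that it contains no triangle and no two disjoint edges. So its edges form a star, and some vertex $a$ lies on exactly one edge. This contradicts $\sum_bg_{ab}=0$.
\end{proof}

\begin{corollary}\label{compact}
{\em(a)} Let $M$ be irreducible. If the image of $\Theta(M,\theta)$ misses some ball in $Z_n$, then the orbit of $M$ is bounded.

{\em(b)} Let $M$ be irreducible. If $M$ is a limit of irreducible tuples which are global for $\theta$, then $M$ is global for $\theta$.
\end{corollary}

\begin{proof}
The $g_{ij}$ and $h_{ijk}$ generate the polynomial invariants of $(A_1,\dots,A_n)$ under conjugation. If the monodromy is irreducible, then the $A_i$ have no common eigenline, so their simultaneous conjugacy class is closed. By the Kempf--Ness theorem \cite{KN}, a bound on the invariants then allows us to conjugate $(A_1,\dots,A_n)$ into a fixed compact set. The monodromy depends continuously on $(A_1,\dots,A_n)$.

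For (a), apply Theorem \ref{apriori} to all branches of the solution over the ball. This bounds the pure braid orbit, and the full orbit is a finite union of translates of it.

For (b), fix $t\in\tilde Z_n$. After conjugation, a subsequence of the corresponding systems (\ref{ode}) converges. The limit has exponents $\theta$, and its monodromy has the same character as $M$. As $M$ is irreducible, this monodromy is conjugate to $M$. Thus $t\notin\Theta(M,\theta)$.
\end{proof}

\end{document}
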